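\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\La{\Lambda}
\def\om{\omega}
\def\eps{\varepsilon}
\def\Sep{\mathcal S}
\def\WW{\mathcal W}
\def\LL{\mathcal L}
\def\sD{\mathsf D}
\def\one{\mathbf 1}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Motility-induced phase separation for large systems of moving particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove motility-induced phase separation in the thermodynamic limit for a
system of self-propelled particles in dimension $d\ge2$. The particles are
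penetrable balls that exert no forces on each other. The speed of a particle is
the geometric mean, over its ball, of a decreasing function $V$ of the local
density. Suppose that $\rho V(\rho)$ increases, decreases and then increases
again, and that the typical number of overlapping particles is large but fixed.
Then the stationary state splits into a dense and a dilute macroscopic region,
with densities close to those predicted by Tailleur and Cates. Deviations from
this picture are exponentially unlikely at surface order, and the particle flux
has an exact plateau as a function of the density. Conversely, an explicit
monotonicity condition on $\rho V(\rho)$ excludes phase separation at all
densities. The stationary law is Gibbsian, and its contours are controlled by
stochastic monotonicity and Shearer's inequality.
\end{abstract}
\maketitle

\section{Introduction}

A basic question about systems of moving particles is whether the motion
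produces collective structures. Duan, de Dios Andres, Pandey, Ramos Docampo,
St\"adler and Hirsch \cite{source} approach it through large deviations.
Motivated by active particles, they find the exponential cost of isolated
clusters of $k$ trajectories in a sparse regime. Their clusters have a fixed
size, and the interaction is a Gibbs weight imposed on independent paths. In
this paper, the interaction is part of the equations of motion, the density is
positive, and the resulting cluster fills a positive fraction of space.

The phenomenon in question is \emph{motility-induced phase separation}.
Self-propelled particles accumulate where they are slow \cite{schnitzer}. If
crowding also slows them down, the feedback can destabilize the homogeneous
state. Tailleur and Cates \cite{tc} predicted that particles with speed
$V(\rho)$ at density $\rho$ separate into two phases if $\rho V(\rho)$ is not
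increasing. In their theory, the two densities are given by the common tangent of
\begin{equation}\label{eq:f}
f(\rho):=\rho\log\rho-\rho+\int_0^\rho\log V(t)\,dt .
\end{equation}
This prediction is central to the physics of active matter; see \cite{ct,intro}.
Rigorous work has gone through hydrodynamic limits, in which propulsion and
tumbling are scaled with the size of the system and the instability is read off
from the limiting equation \cite{erignoux,kebt}. We are not aware of an earlier
proof that the stationary state of self-propelled particles separates into two
macroscopic phases of finite density when all parameters are fixed and only the
volume diverges.

We give such a proof for the following model. A particle is a penetrable ball
of volume one. Each point of the ball that is covered by $m$ other particles
proposes the speed $V(m/n)$, and the particle adopts the geometric mean of the
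proposals. The parameter $n$ is the number of overlaps at which the slowdown is
felt. The propulsion may be of run-and-tumble type. In the presence of
translational noise, it may be any stationary process, including the driven
Ornstein--Uhlenbeck velocities used for micromotors in \cite{source}.

The geometric mean is chosen because it makes the stationary positions exactly
Gibbsian, for every persistence time. This is a many-particle form of
Schnitzer's observation. It has a known analogue for on-site interactions on a
lattice \cite{ttcb}, where the stationary law factorizes and has no spatial
structure. Mappings to equilibrium after coarse-graining are discussed in
\cite{ot,intro}. The Gibbs measure that arises here has a many-body energy and
no symmetry between its phases. The closest results are the phase transitions
of Ruelle \cite{ruelle} for the Widom--Rowlinson model, of Lebowitz, Mazel and
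Presutti \cite{lmp} for a quartic function of the local density, of Dereudre
and Renaud-Chan \cite{drc} for saturated interactions, and of He, Jauslin,
Lebowitz and Peled \cite{hjlp} for a box model. They produce several
grand-canonical states by symmetry, Pirogov--Sinai theory or reflection
positivity. We need a general speed law, and we need to describe the geometry at
a prescribed particle number.

The main contributions are the following.
\begin{enumerate}
\item We prove macroscopic phase separation near the Tailleur--Cates densities
for every sufficiently large fixed $n$, with a large deviation bound of surface
order.
\item We show that the limiting particle flux is exactly constant on the
corresponding interval of densities.
\item We prove the converse half of the Tailleur--Cates criterion under an
explicit condition that does not require $n$ to be large.
\end{enumerate}

The main difficulty is that $n$ stays fixed. The mean-field approximation has
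an error $o(n)$ per unit volume, which exceeds the cost of an interface once the
system is large. We must therefore confine all errors to a neighborhood of the
interface. The key step is Lemma~\ref{lem:key}. It bounds the partition function
of either phase, in a region of arbitrary shape, by the exact pressure of the
torus, with an error $o(n)$ per unit of boundary. The lemma plays the role that
chessboard estimates have in \cite{bk}. It needs neither an induction on contour
sizes nor any mixing property of the phases.

Two limitations should be stated. Our results do not cover particles that
interact through pair forces, or that evaluate $V$ only at their center. For
those models, the stationary law is not known and the coexisting densities are
predicted to be different \cite{solon}. Moreover, we locate the two densities
only up to an error that vanishes as $n\to\infty$, and we bound the perimeter of
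the dense region without determining its shape.

Section~\ref{sec:model} contains the model and the results.
Section~\ref{sec:red} reduces the main theorem to two propositions.
Sections~\ref{sec:part} and \ref{sec:cont} prove the first, and
Section~\ref{sec:ens} proves the second together with the flux plateau.
Section~\ref{sec:hom} treats the homogeneous regime, and Section~\ref{sec:stat}
identifies the stationary law.

\section{Model definition and main results}\label{sec:model}

Fix $d\ge2$ and let $\La:=\R^d/L\Z^d$. Let $B$ be the closed ball of volume one
centered at the origin, let $r$ be its radius, and put $B_y:=y+B$. A
configuration is a finite counting measure $\om$ on $\La$, with total mass
$|\om|$. The number of particles that cover $y$ is
$m(y)=m_\om(y):=\om(B_y)$, so that $\int_\La m(y)\,dy=|\om|$.

The \emph{speed law} is a continuous nonincreasing function
$V:[0,\infty)\to(0,\infty)$ with $V(\infty)>0$. Put
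$K:=\log(V(0)/V(\infty))$. Given $n\ge1$, the speed of a particle at $x$ among
other particles $\om$ is
\[
v(x,\om):=\exp\Big\{\int_{B_x}\log V\big(m_\om(y)/n\big)\,dy\Big\}.
\]
The positions $X=(X_1,\dots,X_N)\in\La^N$ solve the It\^o equations
\begin{equation}\label{eq:dyn}
dX_i=v_i(X)\,U_i(t)\,dt+\sqrt{2Dv_i(X)}\,d\beta_i,\qquad
v_i(X):=v\Big(X_i,\sum_{j\ne i}\delta_{X_j}\Big).
\end{equation}
Here $D\ge0$, the $\beta_i$ are independent Brownian motions, and the propulsion
$U=(U_1,\dots,U_N)$ is a stationary c\`adl\`ag process in $(\R^d)^N$. We take
$U$, $\beta$ and $X(0)$ independent. The $v_i$ are Lipschitz and take values in
$[V(\infty),V(0)]$, so \eqref{eq:dyn} is well posed. For \emph{run-and-tumble
particles}, $D=0$ and the $U_i$ are independent unit vectors, each resampled
uniformly at a fixed positive rate.

Define
\[
H(\om):=\int_\La g(m_\om(y))\,dy,\qquad g(m):=\sum_{j=0}^{m-1}\log V(j/n),
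\]
and let $\pi_N$ be the law on $\La^N$ with density proportional to
$e^{-H(\sum_i\delta_{x_i})}$. We also regard $\pi_N$ as a law on
configurations. The link with the dynamics is the identity
\begin{equation}\label{eq:add}
H(\om+\delta_x)-H(\om)=\log v(x,\om).
\end{equation}

\begin{proposition}[Stationary law]\label{pr:stat}
If $X(0)$ has law $\pi_N$, then $X(t)$ has law $\pi_N$ and is independent of $U$
for every $t$. If $D>0$, or for run-and-tumble particles, the law of $X(t)$
converges to $\pi_N$ in total variation from all initial positions.
\end{proposition}

By the \emph{thermodynamic limit at density} $\rho>0$ we mean that $L\to\infty$
and $N/(nL^d)\to\rho$, with $n$ and $V$ fixed. We call $0<\rho_-<\rho_+$ a
\emph{Maxwell pair} if there are $\mu_*,p_*\in\R$ such that
\begin{equation}\label{eq:W}
W(x):=f(x)-\mu_*x+p_*\ge0\quad\text{for all }x\ge0,
\qquad \{W=0\}=\{\rho_-,\rho_+\}.
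\end{equation}
Since $f'(x)=\log(xV(x))$, this implies $\rho_\pm V(\rho_\pm)=e^{\mu_*}$. By the
equal-area rule, a Maxwell pair exists whenever $xV(x)$ is first strictly
increasing, then strictly decreasing and then strictly increasing.

The density profile of $\om$ is the function $\varrho_\om(x):=m_\om(Lx)/n$ on the
unit torus $\T^d$. For $A\subseteq\T^d$, put
$\varrho_A:=\rho_+\one_A+\rho_-\one_{A^c}$ and write $\Per(A)$ for the
perimeter. The event of phase separation is
\[
\Sep(\eps,u):=\big\{\om:\ \|\varrho_\om-\varrho_A\|_{L^1(\T^d)}\le\eps
\text{ for some $A$ with }\Per(A)\le u\big\}.
\]

\begin{theorem}[Phase separation]\label{thm:main}
Let $\rho_-<\rho_+$ be a Maxwell pair, let $I\subset(\rho_-,\rho_+)$ be compact,
and let $\eps>0$. There are $n_0,u_0,c>0$ such that for all $n\ge n_0$ and
$u\ge u_0$, in the thermodynamic limit at any density $\rho\in I$,
\[
\limsup_{L\to\infty}\frac1{L^{d-1}}\log\pi_N\big(\Sep(\eps,u)^c\big)\le-cnu .
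\]
\end{theorem}

On $\Sep(\eps,u)$, the lever rule $(\rho_+-\rho_-)|A|=\rho-\rho_-$ holds up to
$\eps+o(1)$. For small $\eps$, both phases therefore fill a positive fraction of
the torus. Since the perimeter bound does not depend on $L$, they form domains
of linear size of order $L$.

Next, consider the flux
$J(\om):=(nL^d)^{-1}\sum_{x\in\om}v(x,\om-\delta_x)$, which is the density
times the mean speed.

\begin{corollary}[Flux plateau]\label{cor:flux}
Let $\rho_\pm$ and $I$ be as in Theorem~\ref{thm:main}. For every sufficiently
large $n$, there is a number $j_n$ such that $J\to j_n$ in $\pi_N$-probability in
the thermodynamic limit at every density $\rho\in I$. Moreover,
$j_n\to\rho_\pm V(\rho_\pm)$ as $n\to\infty$.
\end{corollary}

If all $U_i$ have mean $b\ne0$, then Proposition~\ref{pr:stat} shows that the
mean stationary current tends to $j_nb$. Thus, the results include driven systems
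that carry a macroscopic current.

For the converse, define
\[
\theta_n:=\sup_{m\ge1}\ m\Big(\frac{V((m-1)/n)}{V(m/n)}-1\Big),
\]
where $m$ ranges over the integers. This is a discrete form of
$\theta:=\sup_x(-xV'(x)/V(x))$. If $V$ is $C^1$ and $\theta<1$, then
$\theta_n<1$ for all large $n$. Indeed, the term with index $m\ge2$ is at most
$\theta m/(m-1)$, and each fixed term tends to zero as $n\to\infty$.

\begin{theorem}[Homogeneous regime]\label{thm:hom}
Consider the thermodynamic limit at density $\rho>0$, and let $\eps>0$.
\begin{enumerate}
\item[(i)] Let $n\ge1$ satisfy $\theta_n<1$. There are $\ell_0,c>0$ such that,
for large $L$ and every regular partition of $\La$ into cubes $Q$ of side at
least $\ell_0$,
\[
\pi_N\Big(\sum_Q\big|\om(Q)-N|Q|/|\La|\big|>\eps N\Big)\le e^{-cN}.
\]
\item[(ii)] Suppose that the tangent of $f$ at $\rho$ lies strictly below $f$ at
all other points. There are $n_0,c>0$ such that
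$\pi_N(\|\varrho_\om-\rho\|_{L^1}>\eps)\le e^{-cN}$ for $n\ge n_0$ and large $L$.
\end{enumerate}
\end{theorem}

For example, let $V(x)=a+(1-a)e^{-x}$ with $0<a<1$, and put
$a_c:=1/(1+e^2)$. If $a>a_c$ and $n$ is large, there is no phase separation at
any density. If $a<a_c$, then Theorem~\ref{thm:main} applies inside
$(\rho_-,\rho_+)$, and Theorem~\ref{thm:hom}(ii) applies outside
$[\rho_-,\rho_+]$.

\section{Reduction to the grand-canonical ensemble}\label{sec:red}

We first release the particle number. Let $\P$, with expectation $\E$, be the
law of the Poisson process of intensity $n$ on $\La$. For $\mu\in\R$, let $P_\mu$
have density proportional to $e^{\mu|\om|-H(\om)}$ with respect to $\P$. Then
$\pi_N=P_\mu(\,\cdot\mid|\om|=N)$. We write $\nu[\varphi]$ for the expectation
of $\varphi$ under a law $\nu$. Unless stated otherwise, constants $C$ depend
only on $d$, $V$ and the Maxwell pair.

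By \eqref{eq:add}, the Papangelou intensity of $P_\mu$ is $z/v(x,\om)$, where
$z:=ne^\mu$. The Mecke formula therefore gives the Georgii--Nguyen--Zessin
equation
\begin{equation}\label{eq:gnz}
P_\mu\Big[\sum_{x\in\om}v(x,\om-\delta_x)\,\varphi(x,\om-\delta_x)\Big]
=P_\mu\Big[\int_\La z\,\varphi(x,\om)\,dx\Big].
\end{equation}
We also use Preston's comparison theorem; see \cite{gk}. If two finite point
processes have Papangelou intensities with
$\lambda(x,\om)\le\lambda'(x,\om')$ whenever $\om\le\om'$, then the second
dominates the first stochastically. In particular, $P_\mu$ lies between the
Poisson processes of intensities $z/V(0)$ and $z/V(\infty)$.

The first proposition bounds the probability of interfaces. It is uniform in
$\mu$, so the exact coexistence point need not be known.

\begin{proposition}[Grand-canonical estimate]\label{pr:gc}
Assume \eqref{eq:W} and let $\eps>0$. There are $n_0,\delta,c>0$ such that, for
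all $n\ge n_0$ and $u>0$,
\[
\limsup_{L\to\infty}\ \sup_{|\mu-\mu_*|\le\delta}\ \frac1{L^{d-1}}
\log P_\mu\big(\Sep(\eps,u)^c\big)\le-cnu .
\]
\end{proposition}

The second shows that fixing the particle number has a cost of surface order.
Choose $\mu_L$ such that $P_{\mu_L}(|\om|\le N)=1/2$, which is possible by
continuity.

\begin{proposition}[Fixing the particle number]\label{pr:ens}
In the thermodynamic limit at density $\rho$, for all large $L$,
\begin{equation}\label{eq:ens}
\rho V(\infty)/2\le e^{\mu_L}\le2\rho V(0),\qquad
P_{\mu_L}(|\om|=N)\ge\exp\{-C\rho nL^{d-1}\}.
\end{equation}
Assume in addition \eqref{eq:W}, let $I\subset(\rho_-,\rho_+)$ be compact, and
let $\delta>0$. There is $n_0$ such that $|\mu_L-\mu_*|\le\delta$ for $n\ge n_0$,
$\rho\in I$ and all large $L$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\delta$ and $c$ from Proposition~\ref{pr:gc}, and let $n$ be large enough
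for both propositions. Since
$\pi_N\le P_{\mu_L}/P_{\mu_L}(|\om|=N)$, the upper limit in the theorem is at
most $n(C\rho_+-cu)$. This is at most $-cnu/2$ when $u\ge u_0:=2C\rho_+/c$.
\end{proof}

\section{Control of partition functions}\label{sec:part}

This section proves the estimates that replace a cluster expansion. Here and in
Section~\ref{sec:cont}, we assume \eqref{eq:W}. The symbol $o(1)$ denotes a
quantity that tends to zero as $n\to\infty$ and $\mu\to\mu_*$, uniformly in $L$,
$m$ and $y$. We write $E^t:=\{y:\dist(y,E)\le t\}$, and we abbreviate
$\int_E\varphi(m(y))\,dy$ by $\int_E\varphi$.

\subsection{Shearer's inequality}

We need continuum forms of the inequalities of Shearer \cite{shearer} and
Finner \cite{finner}. In the next lemma, $\P$ may have any constant intensity.

\begin{lemma}\label{lem:shearer}
\textup{(i)} Let $\nu$ have finite relative entropy with respect to $\P$, and let
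$h(S)$ be the relative entropy of their restrictions to $S$. For closed $S$,
\[
\int_\La h(y+S)\,dy\le|S|\,h(\La).
\]
\textup{(ii)} Let $F_y(\om)$ be jointly measurable, depend only on
$\om|_{B_y}$, and be bounded below by a constant times $-(1+m(y))$. Then
\[
\log\E\exp\Big\{\int_\La F_y\,dy\Big\}\le\int_\La\log\E e^{F_y}\,dy .
\]
\end{lemma}

\begin{proof}
Partition $\La$ into cubes $q_1,q_2,\dots$ of diameter $t$. Let $h_j\ge0$ be the
conditional relative entropy of the configuration in $q_j$ given the earlier
cubes, so that $\sum_jh_j=h(\La)$. The cubes are independent under $\P$. By
convexity, conditioning on fewer cubes can only decrease $h_j$. The chain rule
thus gives $h(y+S)\le\sum_jh_j\one\{q_j\cap(y+S)\ne\varnothing\}$. The integral
of the right side is at most $|S^t|h(\La)$. Letting $t\to0$ proves (i).

For (ii), we may assume by monotone convergence that the $F_y$ are uniformly
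bounded above. Let $\nu$ have density proportional to $e^{\int F_y\,dy}$. By (i)
with $S=B$ and the Gibbs variational principle,
\[
\log\E e^{\int F_y\,dy}=\int\nu[F_y]\,dy-h(\La)
\le\int\big(\nu[F_y]-h(B_y)\big)\,dy\le\int\log\E e^{F_y}\,dy.\qedhere
\]
\end{proof}

\subsection{Estimates in one ball}

Put $G(m):=\mu m-g(m)+n(1-p_*)$. This sequence is convex because $V$ is
nonincreasing. We have
\[
\frac{dP_\mu}{d\P}=\exp\Big\{\int_\La G-p|\La|\Big\},\qquad
p=p_L(\mu):=\frac1{|\La|}\log\E e^{\int_\La G}.
\]
Write $x=m/n$. The sum $g(m)$ differs from $n\int_0^x\log V$ by at most $K$.
Hence,
\begin{equation}\label{eq:G}
G(m)=n\{x\log x-x+1-W(x)\}+o(1)(n+m).
\end{equation}
Moreover, $\P(m(y)=m)\le e^{-n(x\log x-x+1)}$, and $W\ge0$ grows superlinearly.
Summing over $m$, we obtain
\begin{equation}\label{eq:lap}
\E\exp\big\{G(m(y))+\tfrac34nW(m(y)/n)\big\}
\le\sum_{m\ge0}e^{-nW(m/n)/4+o(1)(n+m)}\le e^{o(n)}.
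\end{equation}

To detect interfaces, we also penalize inhomogeneity within a ball. Put
$\Delta:=\rho_+-\rho_-$ and $a_0:=r/(4\sqrt d)$. Partition $\La$ into a grid of
\emph{small cubes} of side $a\in[a_0,2a_0]$. If two small cubes share a face and
$y$ lies in one of them, then both are contained in $B_y$. For $s\in\{+,-\}$,
call $y$ \emph{regular of type} $s$ if $m(y)/n$ is within $\Delta/3$ of $\rho_s$,
and so is $\om(q)/(n|q|)$ for every small cube $q\subseteq B_y$. Points of
neither type are \emph{irregular}. For $\kappa>0$, set
\[
\WW_y:=\tfrac12W(m(y)/n)+\kappa\one\{y\text{ is irregular}\}.
\]

\begin{lemma}\label{lem:ball}
There is $\kappa>0$, independent of $n$, $L$ and $a$, such that
$\log\E e^{G(m(y))+n\WW_y}\le o(n)$.
\end{lemma}

\begin{proof}
Given $m(y)=m$, each $\om(q)$ with $q\subseteq B_y$ is binomial with parameters
$m$ and $|q|$. If $m/n$ is within $\Delta/6$ of $\rho_+$ or $\rho_-$, Hoeffding's
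inequality bounds the conditional probability that $y$ is irregular by
$Ce^{-c_0n}$, for some $c_0>0$. For all other $m$, we have $W(m/n)\ge c_0'>0$.
With $\kappa:=\min\{c_0,c_0'/4\}$, the conditional expectation of
$e^{\kappa n\one\{y\text{ is irregular}\}}$ is at most $Ce^{nW(m/n)/4}$ in both
cases. Now apply \eqref{eq:lap}.
\end{proof}

We fix this $\kappa$ from now on.

\subsection{Regions of arbitrary shape}

For $s\in\{+,-\}$, let $T_s$ be the affine function that agrees with $G$ at
$\lfloor n\rho_s\rfloor$ and $\lfloor n\rho_s\rfloor+1$. Its slope is
$\log\lambda_s$, where
$\lambda_s:=e^\mu/V(\lfloor n\rho_s\rfloor/n)=\rho_s+o(1)$. By \eqref{eq:G},
\[
b_s:=\log\E e^{T_s(m(y))}=T_s(0)+n(\lambda_s-1)=o(n).
\]
Let $\P_s$, with expectation $\E_s$, be the Poisson law of intensity
$n\lambda_s$. Then $e^{\int_\La T_s}\,d\P=e^{b_s|\La|}\,d\P_s$. The remainder
$\Phi_s:=G-T_s$ is convex, and its increments lie in $[-K,K]$. Thus,
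\begin{equation}\label{eq:Phi}
0\le\Phi_s(m)\le K|m-n\rho_s|,\qquad
p=b_s+\frac1{|\La|}\log\E_se^{\int_\La\Phi_s}\ge b_s .
\end{equation}
The quantity $e^{b_s|E|}\E_se^{\int_E\Phi_s}$ is the partition function of a
region $E$ surrounded by an ideal gas of density close to $\rho_s$. We compare it
with the exact pressure $p$.

\begin{lemma}[Partition function of a region]\label{lem:key}
Uniformly over Borel sets $E\subseteq\La$ and $s\in\{+,-\}$,
\[
b_s|E|+\log\E_se^{\int_E\Phi_s}\le p|E|+o(n)\,|E^{2r}\setminus E| .
\]
\end{lemma}

\begin{proof}
Write $\Phi_s=\Psi+\Xi$, where $\Psi(m):=\Phi_s(m)\one\{s(m-n\rho_s)>0\}$. Both
parts are nonnegative and convex. The part $\Xi$, which faces the other phase,
is nondecreasing if $s=-$ and nonincreasing if $s=+$. Define
\[
\mathcal F(E):=\log\E_s\exp\Big\{\int_\La\Psi+\int_E\Xi\Big\},\qquad
p^\circ:=\mathcal F(\varnothing)/|\La| .
\]
By \eqref{eq:Phi}, $\mathcal F(\La)=(p-b_s)|\La|$.

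We first bound $\mathcal F(E)$ from above. For $t\in[0,1]$, let $\nu^{t,E}$ have
density proportional to $\exp\{\int_\La\Psi+t\int_E\Xi\}$ with respect to $\P_s$.
With primes denoting forward differences, its Papangelou intensity is
\[
n\lambda_s\exp\Big\{\int_{B_x}\Psi'+t\int_{B_x\cap E}\Xi'\Big\}.
\]
This is nondecreasing in $\om$. It is nondecreasing in $E$ if $s=-$ and
nonincreasing in $E$ if $s=+$. In both cases, the comparison theorem gives
$\nu^{t,E}[\Xi(m(y))]\le\nu^{t,\La}[\Xi(m(y))]$, and the right side does not
depend on $y$. Therefore,
\[
\mathcal F(E)-\mathcal F(\varnothing)
=\int_0^1\!\!\int_E\nu^{t,E}[\Xi(m(y))]\,dy\,dt
\le\frac{|E|}{|\La|}\big(\mathcal F(\La)-\mathcal F(\varnothing)\big),
\]
which means that
\begin{equation}\label{eq:up}
\mathcal F(E)\le(p-b_s)|E|+p^\circ|\La\setminus E| .
\end{equation}

We next bound $\mathcal F(E)$ from below. Put $E':=\La\setminus E^{2r}$. The sets
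$E+B$ and $E'+B$ are disjoint, and $\Psi\ge0$. Hence,
\begin{equation}\label{eq:low}
\mathcal F(E)\ge\log\E_se^{\int_E\Phi_s}+\log\E_se^{\int_{E'}\Psi}.
\end{equation}
Let $\nu:=\nu^{0,\La}$ and $\eta:=\nu[\Psi(m(0))]$. The law $\nu$ is translation
invariant, and its relative entropy with respect to $\P_s$ is
$(\eta-p^\circ)|\La|$. The closed set $S:=\{y:\dist(y,E)\ge r\}$ contains
$E'+B$ and is disjoint from $E$. Lemma~\ref{lem:shearer}(i) gives
$h(S)\le(\eta-p^\circ)|\La\setminus E|$. By the variational principle,
\[
\log\E_se^{\int_{E'}\Psi}\ge\eta|E'|-h(S)
\ge p^\circ|\La\setminus E|-\eta|E^{2r}\setminus E| .
\]
When this is combined with \eqref{eq:up} and \eqref{eq:low}, the terms with
$p^\circ$ cancel. We obtain the lemma with $\eta$ in place of $o(n)$.

It remains to show that $\eta=o(n)$. Fix $\xi>0$ and put
$w(x):=\max\{s(x-\rho_s)-\xi,0\}$. By \eqref{eq:W}, there is $\kappa'>0$ with
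$\kappa'w\le W/2$. Where $\Psi(m)$ or $w(m/n)$ is nonzero, we have $T_s+\Psi=G$.
Thus, \eqref{eq:lap} yields
\[
\E_se^{\Psi(m(y))+\kappa'nw(m(y)/n)}
\le1+e^{-b_s}\E e^{G(m(y))+nW(m(y)/n)/2}\le e^{o(n)}.
\]
By Jensen's inequality, $p^\circ\ge0$ and Lemma~\ref{lem:shearer}(ii),
\[
\kappa'n|\La|\,\nu[w(m(0)/n)]
\le\log\nu\big[e^{\kappa'n\int_\La w(m(y)/n)\,dy}\big]\le o(n)|\La| .
\]
Since $\Psi(m)\le Kn(\xi+w(m/n))$, it follows that $\eta/n\le K\xi+o(1)$. As
$\xi$ is arbitrary, the proof is complete.
\end{proof}

\section{Contour estimates}\label{sec:cont}

We derive Proposition~\ref{pr:gc} from two lemmas. One erases small contours, and
the other bounds the probability of those that remain. We state both and prove
the proposition before turning to their proofs.

Fix $\zeta\in(0,\Delta/2)$ and an integer $k$. For large $L$, put
$M:=\lfloor L/(ka_0)\rfloor$, $\ell:=L/M$ and $a:=\ell/k\in[a_0,2a_0]$. Group
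the small cubes into \emph{cells} of side $\ell$, indexed by $(\Z/M\Z)^d$.
Distances between cells are sup-distances between their indices, and two cells
are \emph{neighbors} if they share a face. Let $Q^*$ be the cube of side $3\ell$
concentric with the cell $Q$. We give $Q$ the \emph{label} $s$ if
\[
\int_{Q^*}|m(y)/n-\rho_s|\,dy\le\zeta\ell^d ,
\]
and call it \emph{bad} if it has no label. Since $2\zeta<\Delta$, a cell has at
most one label, and neighbors cannot have opposite labels.

Link two bad cells if their distance is at most $4$. The resulting components are
the \emph{contours}. The width $\wid(\gamma)$ of a contour is the least side of a
discrete cube that contains it. We have $\wid(\gamma)\le4|\gamma|$, where
$|\gamma|$ is the number of cells. For $1\le R\le M/2$, let $\Gamma_R$ be the
union of the contours of width at least $R$. Let $\chi$ be the indicator of the
cells with label $+$.

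\begin{lemma}[Erasing small contours]\label{lem:erase}
There is a $\{0,1\}$-valued function $\chi_R$ on the cells with the following
properties. It takes equal values on any two neighbors outside $\Gamma_R$. It
equals $\chi$ on all cells within distance $2$ of $\Gamma_R$. It differs from
$\chi$ on at most $\sum_{\wid(\gamma)<R}\wid(\gamma)|\gamma|$ cells.
\end{lemma}

\begin{lemma}[Peierls bound]\label{lem:peierls}
For every sufficiently small $\zeta$, there are $k,n_0,\delta,c_1>0$ such that,
for $n\ge n_0$, $|\mu-\mu_*|\le\delta$, all large $L$, all $R$ and every set
$\Gamma$ of cells,
\[
P_\mu(\Gamma_R=\Gamma)\le e^{-c_1n|\Gamma|}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{pr:gc}]
Choose the parameters as in Lemma~\ref{lem:peierls}, and put $\tau:=c_1n$. At
most $C^j$ possible contours of size $j$ contain a given cell. For large $n$, the
sum over the possible values of $\Gamma_R$ therefore satisfies
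\[
\sum_\Gamma e^{-\tau|\Gamma|/2}
\le\exp\Big\{M^d\sum_{j\ge R/4}C^je^{-\tau j/2}\Big\}
\le\exp\{M^de^{-\tau R/16}\}.
\]
Put $x_R:=\zeta M^dR^{-2}+uM^{d-1}/(4d)$. For large $n$, we have
$e^{-\tau R/16}\le\tau\zeta R^{-2}/2$ for all $R\ge1$. Consequently,
\begin{equation}\label{eq:tail}
P_\mu(|\Gamma_R|>x_R)\le\exp\{-\tau x_R/2+M^de^{-\tau R/16}\}
\le\exp\{-\tau uM^{d-1}/(8d)\}.
\end{equation}
Moreover, Lemmas~\ref{lem:shearer}(ii) and \ref{lem:ball}, together with
$p\ge b_s=o(n)$, give
\begin{equation}\label{eq:vol}
P_\mu\Big(\int_\La W(m(y)/n)\,dy>\zeta|\La|\Big)
\le e^{-(\zeta/2-o(1))n|\La|}\le e^{-\zeta n|\La|/4},
\end{equation}
after increasing $n_0$ and decreasing $\delta$.

Let $R_*$ be the power of two in $[M^{2/3},2M^{2/3})$. Suppose that the event in
\eqref{eq:vol} fails and that $|\Gamma_R|\le x_R$ for $R=1,2,4,\dots,R_*$. Let
$LA$ be the union of the cells with $\chi_{R_*}=1$. For large $L$,
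Lemma~\ref{lem:erase} gives $\Per(A)\le2dx_{R_*}M^{1-d}\le u$. The number of
cells that are bad or satisfy $\chi_{R_*}\ne\chi$ is at most
\[
x_1+\sum_{R=1,2,4,\dots,R_*/2}2Rx_R\le5\zeta M^d+CuM^{d-1/3}\le6\zeta M^d .
\]
On these cells, we use $|x-\rho_\pm|\le C+W(x)$. Every other cell has the label
prescribed by $A$. Hence, $\|\varrho_\om-\varrho_A\|_{L^1}\le C\zeta$, which is at
most $\eps$ if $\zeta$ was chosen small enough. Since $M\ge L/(2ka_0)$, a union
bound over \eqref{eq:vol} and the $O(\log M)$ events in \eqref{eq:tail} proves
the proposition.
\end{proof}

\subsection{Erasing small contours}

\begin{proof}[Proof of Lemma~\ref{lem:erase}]
Regard pairs of neighboring cells as edges. Every edge on which the discrete
gradient $\nabla\chi$ is nonzero has a bad endpoint, and no edge meets two
contours. Let $\gamma$ be a contour of width less than $R$, contained in a cube
$\square_\gamma$ of side $\wid(\gamma)$. Let $\alpha_\gamma$ equal $\nabla\chi$ on
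the edges that meet $\gamma$, and let it vanish elsewhere.

If an elementary square contains a cell of $\gamma$, then all its bad cells lie
in $\gamma$, so $\alpha_\gamma=\nabla\chi$ on its four edges. On the edges of any
other square, $\alpha_\gamma=0$. Thus, $\alpha_\gamma$ has zero circulation around
every square. After lifting a neighborhood of $\square_\gamma$ to $\Z^d$, we can
write $\alpha_\gamma=\nabla\phi_\gamma$ with $\phi_\gamma$ integer-valued. The
complement of $\square_\gamma$ is connected because $d\ge2$, so we may take
$\phi_\gamma=0$ there. This defines $\phi_\gamma$ on the torus.

The function $\phi_\gamma$ is constant on every connected set that avoids
$\gamma$. In particular, it vanishes on each line in the first coordinate
direction that misses $\gamma$, so its support has at most $\wid(\gamma)|\gamma|$
cells. If $\gamma'$ is a contour of width at least $R$, the cells within
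distance $2$ of $\gamma'$ form a connected set. This set avoids $\gamma$ and is
not contained in $\square_\gamma$, so $\phi_\gamma$ vanishes on it. Finally, the
gradient of $\tilde\chi:=\chi-\sum_{\wid(\gamma)<R}\phi_\gamma$ is supported on
edges that meet $\Gamma_R$. Hence, $\chi_R:=\one\{\tilde\chi\ge1\}$ has all three
properties.
\end{proof}

\subsection{The Peierls bound}

Cutting along labeled cells will cost an amount of order $\zeta\ell^{d-1}$ per
cell. We first show that a bad cell pays much more.

\begin{lemma}[Cost of a bad cell]\label{lem:bad}
There is $c_2>0$, independent of $\zeta$, such that for $k\ge k(\zeta)$ every bad
cell satisfies $\int_{Q^*}\WW_y\,dy\ge c_2\zeta^{1-1/d}\ell^{d-1}$.
\end{lemma}

\begin{proof}
Put $w:=\int_{Q^*}\WW_y\,dy$. Let $E$ be the union of the small cubes
$q\subseteq Q^*$ with $\om(q)/(n|q|)>(\rho_++\rho_-)/2$. If a small cube in $E$
shares a face with one in $Q^*\setminus E$, then all its points are irregular.
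The perimeter of $E$ relative to $Q^*$ is therefore at most $Cw$. By the relative
isoperimetric inequality, either $E$ or $Q^*\setminus E$ has volume at most
$Cw^{d/(d-1)}$. Thus, there is $s$ such that all points of $Q^*$, except for a
set of volume $C(w+w^{d/(d-1)})$, are regular of type $s$.

At these regular points, $\rho_s$ is the zero of $W$ closest to $m(y)/n$.
Moreover, $\dist(x,\{\rho_-,\rho_+\})\le3^{-d-1}\zeta+C_\zeta W(x)$ for all
$x\ge0$. Since $Q$ is bad,
\[
\zeta\ell^d<\int_{Q^*}|m(y)/n-\rho_s|\,dy
\le\zeta\ell^d/3+C_\zeta'w+Cw^{d/(d-1)} .
\]
One of the last two terms exceeds $\zeta\ell^d/3$. For large $\ell$, either
alternative implies the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:peierls}]
Fix $k\ge k(\zeta)$ with $ka_0>2r$. We may assume that $\Gamma\ne\varnothing$,
and we work on the event $\{\Gamma_R=\Gamma\}$. For $y$ outside the cells of
$\Gamma$, put $\sigma(y):=+$ if $\chi_R=1$ on the cell of $y$, and $\sigma(y):=-$
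otherwise. The complement of $\Gamma$ has at most $2d|\Gamma|$ components, so
there are at most $4^{d|\Gamma|}$ possibilities for $\sigma$.

Let $t(y)$ be the sup-distance from $y$ to the union of the cells of $\Gamma$. By
Lemma~\ref{lem:bad},
\begin{equation}\label{eq:gain}
\int_{\{t\le\ell\}}\WW_y\,dy\ge3^{-d}c_2\zeta^{1-1/d}\ell^{d-1}|\Gamma| .
\end{equation}
A cell outside $\Gamma$ and within distance $2$ of it is not bad. By
Lemma~\ref{lem:erase}, its label is $\sigma$. Hence, by \eqref{eq:Phi}, the
integral of $\Phi_{\sigma(y)}(m(y))$ over $\{\ell<t\le2\ell\}$ is at most
$5^dKn\zeta\ell^d|\Gamma|$. Consider the layers
$S_j:=\{\ell+2r(j-1)<t\le\ell+2rj\}$ for $1\le j\le\lfloor\ell/(2r)\rfloor$. At
least one of them satisfies
\begin{equation}\label{eq:loss}
\int_{S_j}\Phi_{\sigma(y)}(m(y))\,dy\le Cn\zeta\ell^{d-1}|\Gamma| .
\end{equation}
We take $\zeta$ so small that $c_3:=3^{-d}c_2\zeta^{1-1/d}-C\zeta>0$.

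Now fix a possible pair $(\sigma,j)$, and let $\mathcal A$ be the event that
\eqref{eq:gain} and \eqref{eq:loss} hold. The torus is the disjoint union of the
layer $S_j$, the core $O:=\{t\le\ell+2r(j-1)\}$, and the two sets
$E_s:=\{t>\ell+2rj,\ \sigma=s\}$. The sign $\sigma$ is constant within distance
$\ell$ of every point of $E_s$. Therefore, $E_s+B+B$ avoids $O$ and has sign
$s$, the sets $E_++B$ and $E_-+B$ are disjoint, and
$E_s^{2r}\setminus E_s\subseteq O\cup S_j$. Define
\[
F_y:=\begin{cases}G(m(y))+n\WW_y,&y\in O,\\ T_{\sigma(y)}(m(y)),&y\notin O.\end{cases}
\]
On $\mathcal A$, we have
\begin{equation}\label{eq:split}
\int_\La G\le\int_\La F_y\,dy+\sum_s\int_{E_s}\Phi_s-c_3n\ell^{d-1}|\Gamma| .
\end{equation}

Adding a point in $E_s+B$ multiplies $e^{\int F_y\,dy}$ by exactly $\lambda_s$.
Under the law with density proportional to $e^{\int F_y\,dy}$, the
configurations in $E_++B$ and $E_-+B$ are thus independent Poisson processes with
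intensities $n\lambda_+$ and $n\lambda_-$. Using this factorization, then
Lemmas~\ref{lem:shearer}(ii) and \ref{lem:ball}, and then Lemma~\ref{lem:key},
we find
\begin{align*}
\log\E\exp\Big\{\int_\La F_y\,dy+\sum_s\int_{E_s}\Phi_s\Big\}
&=\log\E e^{\int F_y\,dy}+\sum_s\log\E_se^{\int_{E_s}\Phi_s}\\
&\le o(n)|O\cup S_j|+\sum_s\Big(b_s|E_s|+\log\E_se^{\int_{E_s}\Phi_s}\Big)\\
&\le o(n)|O\cup S_j|+p\big(|E_+|+|E_-|\big).
\end{align*}
Since $p\ge b_s=o(n)$ and $|O\cup S_j|\le(5\ell)^d|\Gamma|$, the last line is at
most $p|\La|+o(n)\ell^d|\Gamma|$. The term $p|\La|$ cancels against the
normalization of $P_\mu$, and \eqref{eq:split} gives
\[
P_\mu(\mathcal A)\le\exp\big\{-n|\Gamma|\big(c_3\ell^{d-1}-o(1)\ell^d\big)\big\}.
\]
Here $\ell\in[ka_0,2ka_0]$, with $k$ fixed. Summing over the at most
$4^{d|\Gamma|}\ell/r$ pairs $(\sigma,j)$ proves the lemma for large $n$ and small
$\delta$.
\end{proof}

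\section{Fixed particle number and the flux plateau}\label{sec:ens}

To reach exactly $N$ particles, we exchange a slab between a sample with too few
particles and a sample with too many.

\begin{proof}[Proof of Proposition~\ref{pr:ens}]
The bounds on $e^{\mu_L}$ follow from the two-sided Poisson comparison and the
law of large numbers. In particular, $P_{\mu_L}$ is dominated by the Poisson
process of intensity $2e^K\rho n$.

Let $\om,\om'$ be independent with law $P_{\mu_L}$. Let $\mathcal E$ be the event
that $\om+\om'$ has at most $C\rho nL^{d-1}$ points in every slab
$\{t\le x_1\le t+4r\}$. For a suitable $C$, its probability tends to one. Thus,
$\mathcal E\cap\{|\om|\le N<|\om'|\}$ has probability at least $1/5$ for large
$L$. Order the points of $\om+\om'$ by their first coordinate in $[0,L)$. Let
$\Theta_j$ transfer each of the first $j$ points to the other configuration, or
all points if there are fewer than $j$. This involution preserves $\P\otimes\P$
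and $\mathcal E$.

The map $\Theta_j$ exchanges the two configurations between two hyperplanes. It
preserves $m_\om(y)+m_{\om'}(y)$ for all $y$. It also preserves the unordered
pair $\{m_\om(y),m_{\om'}(y)\}$, unless $y$ is within distance $r$ of one of the
hyperplanes. Since $0\le g(m)-m\log V(\infty)\le Km$, it changes $H(\om)+H(\om')$
by at most $C\rho nL^{d-1}$ on $\mathcal E$. As $j$ increases, the size of the
first configuration moves from $|\om|$ to $|\om'|$ in unit steps. If
$|\om|\le N<|\om'|$, it equals $N$ for some $j$, and $j\le C\rho nL^d$ on
$\mathcal E$. A union bound and a change of variables give
\[
\tfrac15\le C\rho nL^d\,e^{C\rho nL^{d-1}}P_{\mu_L}(|\om|=N),
\]
which proves \eqref{eq:ens}.

For the last assertion, put $t:=\mu_L-\mu_*$. Whatever the sign of $t$, the event
$\{t|\om|\le tN\}$ has $P_{\mu_L}$-probability at least $1/2$. Therefore,
\[
p_L(\mu_L)-p_L(\mu_*)\le(tN+\log2)/|\La| .
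\]
Lemma~\ref{lem:shearer}(ii) and \eqref{eq:lap} give $p_L(\mu_*)\le o(n)$ as
$n\to\infty$. The inequality $p\ge b_s$ in \eqref{eq:Phi} holds for every $\mu$.
With $b_s^*$ and $\lambda_s^*$ denoting the values at $\mu_*$, it gives
\[
p_L(\mu_L)\ge b_s^*+n\lambda_s^*(e^t-1)\ge b_s^*+n\lambda_s^*t .
\]
Hence, $t(\lambda_s^*-N/(nL^d))\le o(1)$ for both signs $s$. Since
$\lambda_s^*\to\rho_s$ and $I$ has positive distance from $\rho_\pm$, we conclude
that $|t|\le\delta$ for large $n$ and $L$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:flux}]
Partition $\La$ into congruent cubes of side between $3r$ and $6r$, with an even
number in each direction. Split them into the $2^d$ parity classes. Under
$P_{\mu_L}$, condition on the points outside the cubes of one class. The
interaction has range $2r$, so the sums
$\sum_{x\in\om\cap Q}v(x,\om-\delta_x)$ for the cubes $Q$ of this class become
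independent. By the conditional form of \eqref{eq:gnz}, each has mean
$ne^{\mu_L}|Q|$. Each is also dominated by $V(0)$ times a Poisson variable of
bounded mean. By Bernstein's inequality,
$P_{\mu_L}(|J-e^{\mu_L}|>\xi)$ is exponentially small in $L^d$ for every
$\xi>0$. Thus, \eqref{eq:ens} shows that $J-e^{\mu_L}\to0$ in
$\pi_N$-probability.

It remains to show that $\mu_L$ has a limit that does not depend on $\rho\in I$.
Choose $\eps$ with $I\subset(\rho_-+2\eps,\rho_+-2\eps)$. By the isoperimetric
inequality on $\T^d$, there is $u>0$ such that $\Per(A)\le u$ implies
$\Delta\min\{|A|,1-|A|\}\le\eps$. For large $n$, Propositions~\ref{pr:gc} and
\ref{pr:ens} then show that $|\om|/(nL^d)$ is within $2\eps$ of $\rho_-$ or
$\rho_+$ with $P_{\mu_L}$-probability tending to one. By the choice of $\mu_L$,
each alternative has probability tending to $1/2$. For large $L$ and all
$t\in\R$, it follows that
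\[
p_L(\mu_L+t)\ge p_L(\mu_L)+n\max\{t(\rho_-+2\eps),\,t(\rho_+-2\eps)\}-L^{-d}\log3 .
\]
By the usual subadditivity argument for a locally stable interaction of finite
range, the convex functions $p_L$ converge locally uniformly to a function
$p_\infty$. At every limit point of $\mu_L$, the subdifferential of $p_\infty$
contains $n[\rho_-+2\eps,\rho_+-2\eps]$. A convex function has at most one such
point, say $\mu^{(n)}$. We put $j_n:=e^{\mu^{(n)}}$. Proposition~\ref{pr:ens}
gives $j_n\to e^{\mu_*}$.
\end{proof}

\section{The homogeneous regime}\label{sec:hom}

Part (i) of Theorem~\ref{thm:hom} rests on a variance bound that allows the
activity to depend on the position.

\begin{lemma}[Variance bound]\label{lem:var}
Suppose that $\theta_n<1$. Let $z:\La\to(0,\infty)$ and $\phi:\La\to\R$ be
bounded and measurable. Let $P$ be the law with Papangelou intensity
$z(x)/v(x,\om)$, and put $F:=\sum_{x\in\om}\phi(x)$. Then
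\[
\Var_P(F)\le\frac1{1-\theta_n}P\Big[\sum_{x\in\om}\phi(x)^2\Big].
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
(i) Let $\phi$ equal $1$ or $-1$ on each cube of the partition. Apply
Lemma~\ref{lem:var} with $z=ne^{\mu_L+t\phi}$ for $t\in[0,1]$. By \eqref{eq:ens}
and Poisson domination, the second derivative of $\log P_{\mu_L}[e^{tF}]$ is at
most $CN/(1-\theta_n)$. Chernoff's bound and a union bound over the signs give
\[
P_{\mu_L}\Big(\sum_Q\big|\om(Q)-P_{\mu_L}[\om(Q)]\big|>\eps N/2\Big)
\le2^{|\La|/\ell_0^d}e^{-3cN}\le e^{-2cN},
\]
where $c>0$ does not depend on $\ell_0$, and $\ell_0$ is large. The means
$P_{\mu_L}[\om(Q)]$ are all equal. On $\{|\om|=N\}$, the sum in the theorem is
therefore at most twice the sum above. Dividing by the lower bound in
\eqref{eq:ens} proves (i).

(ii) Define $W$ and $G$ using the tangent at $\rho$, with $\mu=\mu_*=f'(\rho)$.
Then \eqref{eq:G} and \eqref{eq:lap} remain valid. Extend $G$ by linear
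interpolation. On $\{|\om|=N\}$, convexity gives
$\int_\La G\ge|\La|G(N/|\La|)$. By \eqref{eq:G} and Stirling's formula,
$\E[e^{\int_\La G};|\om|=N]\ge e^{-o(n)|\La|}$ for large $L$. Hence,
Lemma~\ref{lem:shearer}(ii) and \eqref{eq:lap} show that
\[
\pi_N\Big(\int_\La W(m(y)/n)\,dy>\zeta|\La|\Big)\le e^{-(3\zeta/4-o(1))n|\La|}
\]
for every $\zeta>0$. Since $|x-\rho|\le\eps/2+C_\eps W(x)$, this proves (ii).
\end{proof}

We prove Lemma~\ref{lem:var} by the Bochner method of \cite{kl,bcdp}. We use
a birth rate that does not depend on the configuration, and let each particle die
at a rate equal to its speed. With this choice, the error term is controlled by
$\theta_n$.

\begin{proof}[Proof of Lemma~\ref{lem:var}]
Write $\om\pm x$ for $\om\pm\delta_x$, put $\sD_x\psi(\om):=\psi(\om+x)-\psi(\om)$,
and define
\[
\LL\psi(\om):=\int z(x)\sD_x\psi(\om)\,dx-\sum_{x\in\om}v(x,\om-x)\sD_x\psi(\om-x).
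\]
Equation \eqref{eq:gnz} holds for $P$. For functions of polynomial growth in
$|\om|$, it gives
\begin{equation}\label{eq:form}
-P[\varphi\,\LL\psi]=P\Big[\int z(x)\,\sD_x\varphi\,\sD_x\psi\,dx\Big].
\end{equation}
Let $\psi(\om)$ be the expected integral of $F-P[F]$ along the process generated
by $\LL$, started at $\om$ and stopped at the empty configuration. The particle
number is dominated by an $M/M/\infty$ queue, so $\psi$ has polynomial growth. The
equation $-\LL\psi=F-P[F]$ holds at nonempty configurations by first-step
analysis. It also holds at the empty one, because both sides have mean zero.

A direct computation gives
\[
\sD_x\LL\psi(\om)=\LL\sD_x\psi(\om)-v(x,\om)\sD_x\psi(\om)
+\sum_{y\in\om}\big(v(y,\om-y)-v(y,\om-y+x)\big)\sD_y\psi(\om-y+x).
\]
Insert this into \eqref{eq:form} with $\varphi=-\LL\psi$. The first term
contributes a nonnegative amount, again by \eqref{eq:form}. Applying
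\eqref{eq:gnz} to the other two terms, we obtain
\[
\Var_P(F)=P[(\LL\psi)^2]\ge
P\Big[\sum_{x\in\om}a_x^2-\sum_{x\ne y\in\om}c_{xy}a_xa_y\Big],
\]
where $a_x:=v(x,\om-x)\sD_x\psi(\om-x)$ and
\[
c_{xy}:=\frac{v(y,\om-x-y)}{v(y,\om-y)}-1
=\exp\Big\{\int_{B_x\cap B_y}\log\frac{V((m(w)-2)/n)}{V((m(w)-1)/n)}\,dw\Big\}-1 .
\]
The matrix $(c_{xy})$ is symmetric and has nonnegative entries. By Jensen's
inequality on $B_x$,
\[
c_{xy}\le\int_{B_x\cap B_y}\Big(\frac{V((m(w)-2)/n)}{V((m(w)-1)/n)}-1\Big)dw .
\]
Each $w\in B_x$ lies in $B_y$ for exactly $m(w)-1$ points $y\ne x$. All row sums
are therefore at most $\theta_n$, and
$\Var_P(F)\ge(1-\theta_n)P[\sum_xa_x^2]$. On the other hand, \eqref{eq:form} with
$\varphi=F$ and \eqref{eq:gnz} give $\Var_P(F)=P[\sum_x\phi(x)a_x]$. The
Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{The stationary law}\label{sec:stat}

In this section, $N$, $L$ and $n$ are fixed, and constants may depend on them.

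\begin{proof}[Proof of Proposition~\ref{pr:stat}]
Condition on $U$. The generator at time $t$ is
$\sum_iv_i(U_i(t)\cdot\nabla_i+D\nabla_i^2)$. By \eqref{eq:add}, the function
$v_ie^{-H}$ does not depend on $x_i$. Hence, $e^{-H}$ solves the forward equation
for every realization of $U$. To justify invariance with Lipschitz coefficients,
mollify $e^{-H}$ and $v_ie^{-H}$, and replace $v_i$ by the quotient of the
mollified functions. The smoothed dynamics has the same structure and preserves
the mollified density. The smoothed coefficients converge uniformly, so
Gronwall's inequality allows us to pass to the limit. Thus, $\pi_N$ is invariant
conditionally on $U$, which is the first assertion.

Suppose that $D>0$. On each unit time interval on which $|U|$ is bounded by a
given constant, Aronson's estimate \cite{aronson} bounds the transition density
from below. Since $U$ is stationary, almost surely one such constant works for
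infinitely many disjoint intervals. Doeblin's argument gives convergence
conditionally on $U$, and dominated convergence removes the conditioning.

For run-and-tumble particles, $(X,U)$ is a Markov process, and we verify
Doeblin's condition. Let $e_0,\dots,e_d$ be the unit vectors pointing to the
vertices of a regular simplex, so that $\sum_je_j=0$. Fix a small $T>0$, and
consider the event that each particle $i$ behaves as follows during $[0,T]$. It
tumbles exactly $d+2$ times, first before time $T^2$ and last after time
$T-T^2$. Its intermediate tumbling times satisfy
$|t_{ij}-jT/(d+1)|\le T/(4(d+1))$ for $1\le j\le d$. Its first $d+1$ new
directions are within distance $T$ of $e_0,\dots,e_d$, in this order. This event
has positive probability, independent of the initial state, and leaves the final
directions uniform.

Condition on this event and on all variables except $\mathbf t=(t_{ij})$. Then
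$\mathbf t$ is uniform on a cube in $\R^{dN}$ of side proportional to $T$. By
Gronwall's inequality, two choices $\mathbf t,\mathbf t'$ give trajectories within
distance $O(|\mathbf t-\mathbf t'|)$. Since $v_i(X(t))=v_i(X(0))+O(T)$, it follows
that
\[
X_i(T)-X_i'(T)=v_i(X(0))\sum_{j=1}^d(t_{ij}-t_{ij}')(e_{j-1}-e_j)
+O(T|\mathbf t-\mathbf t'|).
\]
The linear part has a uniformly bounded inverse. At the center of the cube, we
have $X(T)=X(0)+O(T^2)$. For small $T$, the Lipschitz inverse function theorem
shows that $\mathbf t\mapsto X(T)$ is bi-Lipschitz and covers a ball of radius
$cT$ around $X(0)$. The law of $(X(T),U(T))$ thus dominates a fixed multiple of the
product of Lebesgue measure on this ball and the uniform law of the directions.
Finitely many iterations cover the connected compact space $\La^N$. This gives
Doeblin's condition and completes the proof.
\end{proof}

\end{document}
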